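\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\textbf{Continuous right-inverses in Banach spaces\\[2mm] without continuity of the derivative}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{1cm}

\textbf{Abstract.} We prove a surjection theorem with continuous right-inverse, on a ball of optimal radius, which contains the theorem of Ekeland and S\'er\'e and applies to every Fr\'echet differentiable map with uniformly surjective derivative. We deduce an inverse function theorem for everywhere differentiable maps between Banach spaces. For Lipschitz, G\^ateaux differentiable maps we show that both results fail.
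\vspace{1cm}

\section{Introduction}

Ekeland's surjection theorem \cite{IE} solves the equation $f(x)=y$ under a bound on a right-inverse of $Df$, with no assumption on the way $Df(x)$ varies with $x$. Motivated by their approach to problems with loss of derivatives \cite{ES1}, Ekeland and S\'er\'e \cite{ES2} showed that the solution can be chosen continuously in $y$, provided $f$ is Lipschitz and $Df$ has a weak continuity property. The present paper is about these two additional requirements. The first can always be dropped. The second can be dropped for Fr\'echet derivatives, but not for G\^ateaux derivatives.
\medskip

Throughout, $X$ and $Y$ are real Banach spaces, $B(x,r)$ and $\bar B(x,r)$ are the open and closed balls, and $B=B(0,R)\subset X$. Here are the two results just mentioned.

\begin{theorem}[\cite{IE}]\label{thmE}
Let $f:B\to Y$ be continuous and G\^ateaux differentiable, with $f(0)=0$. Suppose that each $Df(x)$ has a linear right-inverse $L(x)$ and that $\sup_B\|L\|<m$. If $\|y\|<R/m$, then $y=f(x)$ for some $x$ with $\|x\|\le m\|y\|$.
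\end{theorem}

\begin{theorem}[\cite{ES2}]\label{thmES}
Let $f:B\to Y$ with $f(0)=0$, let $L:B\to\mathcal L(Y,X)$ and $0\le a<1$. Suppose that:

\noindent $(i)$ $f$ is Lipschitz and G\^ateaux differentiable;

\noindent $(ii)$ for each $(x,w)\in B\times Y$, one has $\|Df(x')L(x)w-w\|\le a\|w\|$ for all $x'$ near $x$;

\noindent $(iii)$ $\sup_B\|L\|<m$.

\noindent Then $f$ has a continuous right-inverse $g$ on $B(0,(1-a)R/m)$, with $\|g(y)\|\le\frac m{1-a}\|y\|$. It is the only continuous right-inverse on this ball with $g(0)=0$ if, moreover:

\noindent $(iv)$ $f$ is uniformly Fr\'echet differentiable on $B$ and each $Df(x)$ is left-invertible.
\end{theorem}

Since then, Ivanov, Jaramillo, Lajara and Zlateva \cite{IJLZ} have obtained continuous selections for maps admitting a suitable pseudo-Jacobian. They also proved local invertibility of a continuous, G\^ateaux differentiable map when
\begin{equation}\label{osc}
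\limsup_{x'\to x}\|Df(x')-Df(x)\|<\|Df(x)^{-1}\|^{-1}.
\end{equation}
Hamamdjiev and Zlateva \cite{HZ} consider maps whose G\^ateaux derivative is strongly continuous and has a uniformly bounded inverse. They construct continuous right-inverses on compact sets, and a global inverse under \eqref{osc}. In finite dimension, a differentiable map with everywhere invertible derivative is a local homeomorphism, by a theorem of \v Cernavski\u\i\ \cite{Ce} (see also Saint Raymond \cite{SR}). Lakzian \cite{La} has extended this to Banach spaces under additional hypotheses of non-expansiveness type.
\medskip

One would like the assumptions of Theorem \ref{thmE} to be sufficient for a continuous selection. They are not, even in the plane.
\medskip

{\bf Example A.} Let $\chi:\R\to[0,1]$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. On the unit disc of $\C$, put $f(0)=0$ and
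\[
f(re^{i\theta})=re^{i\psi},\qquad \psi=\theta+2\pi\chi(\theta/r),\qquad -\pi<\theta\le\pi .
\]
This map is continuous, and smooth away from $0$. Each ray from $0$ has an initial segment on which $f$ is the identity, so $f$ has the G\^ateaux derivative $I$ at $0$. Elsewhere, the matrix of $Df$ in polar frames has rows $(1,0)$ and $(r\psi_r,\psi_\theta)$. As $r\psi_r$ is bounded and $\psi_\theta\ge1$, its inverse is uniformly bounded. However, $|f(z)|=|z|$ and $f$ has degree $2$ on every circle centered at $0$. So it has no continuous right-inverse on any of these circles.
\medskip

What, then, is really needed? Let $U\subset X$ be open and let $d(x)=\dist(x,X\setminus U)$, with $d=\infty$ if $U=X$. Our main result uses a single assumption, of a pointwise nature.

\begin{theorem}\label{main}
Let $f:U\to Y$ be continuous, $m>0$ and $0\le a<1$. Assume the following:
\smallskip

\noindent $(H)$ For each $(x,w)\in U\times Y$ there is $v\in X$ such that $\|v\|\le m\|w\|$ and
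\[
\|f(x'+tv)-f(x')-tw\|\le at\|w\|+o\big(\|x'-x\|+t\big)\quad\text{as }x'\to x,\ t\to0^+ .
\]
Let $\mathcal D=\{(x,y)\in U\times Y:\ m\|y-f(x)\|<(1-a)\,d(x)\}$. Then, for every $M>\frac m{1-a}$, there is a continuous map $S:\mathcal D\to U$ such that
\[
f(S(x,y))=y\qquad\text{and}\qquad\|S(x,y)-x\|\le M\|y-f(x)\| .
\]
In particular, if $U=B$ and $f(0)=0$, then $g=S(0,\cdot)$ is a continuous right-inverse of $f$ on $B(0,(1-a)R/m)$, and $\|g(y)\|\le M\|y\|$.
\end{theorem}

Thus the solution depends continuously on the starting point $x$ as well as on $y$. The map $f=(1-a)I$, with $m=1$, shows that the radius and the constant $m/(1-a)$ are optimal.

\begin{corollary}\label{cor}
The existence statement of Theorem \ref{thmES} remains true, with the same constants, in each of the following cases:

\noindent $(a)$ in $(i)$, ``Lipschitz'' is replaced by ``continuous'';

\noindent $(b)$ $(i)$ is replaced by Fr\'echet differentiability, and $(ii)$ is required only for $x'=x$.

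\noindent In particular, if $f$ is Fr\'echet differentiable, the point $x$ of Theorem \ref{thmE} can be chosen continuously in $y$.
\end{corollary}

Indeed, $(H)$ holds with $v=L(x)w$ and a constant smaller than $m$. In case $(a)$, apply the mean value inequality on the segment $[x',x'+tv]$. In case $(b)$, subtract the first-order expansions of $f(x'+tv)$ and $f(x')$ at $x$. Note that $(i)$ implies Fr\'echet differentiability when $\dim X<\infty$, so that the continuity requirement in $(ii)$ is then superfluous.

\begin{remark}
For a Fr\'echet differentiable map, $(H)$ just says that $\|Df(x)v-w\|\le a\|w\|$ has a solution with $\|v\|\le m\|w\|$. No linear right-inverse is involved. In this class the condition is also necessary: if $S$ exists, the vectors $v=t^{-1}(S(x,f(x)+tw)-x)$, with $t$ small, show that $(H)$ holds with $m=M$ and any $a>0$.
\end{remark}

\begin{remark}
Let $f(0)=0$ and $U=B$, with $R\le\infty$. Suppose that $(H)$ holds at $x$ with a constant $m(\|x\|)$, where $m(\cdot)$ is nondecreasing. Then $f$ has a continuous right-inverse on every ball $B(0,R')$ with $R'<(1-a)\int_0^R dr/m(r)$, and on $Y$ if the integral diverges. To see this, take $0=r_0<r_1<\dots$ in $[0,R)$ and $M_j>m(r_{j+1})/(1-a)$. Let $S_j$ be given by Theorem \ref{main} on $B(0,r_{j+1})$ with the constant $M_j$, and let $P_j$ be the radial retraction of $Y$ onto the closed ball of radius $R_j=\sum_{i<j}(r_{i+1}-r_i)/M_i$. The maps $g_0=0$, $g_{j+1}=S_j(g_j,P_{j+1})$ satisfy $f\circ g_j=P_j$, $\|g_j\|\le r_j$, and $g_{j+1}=g_j$ on $\bar B(0,R_j)$. It remains to choose $r_j$, $M_j$ so that $\sup_jR_j$ is large enough.
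\end{remark}

{\bf Example B.} Let $\phi(z)=e^{i\vartheta(|z|)}z$, where $\vartheta$ is smooth, equal to $\pi$ near $0$ and to $0$ on $[\frac12,\infty)$. On the discs $B(2^{-n},4^{-n})\subset\C$, $n\ge2$, put $f(z)=2^{-n}+4^{-n}\phi(4^n(z-2^{-n}))$, and let $f(z)=z$ elsewhere. Then $f$ is Fr\'echet differentiable and $Df^{-1}$ is bounded, so $(H)$ holds. But $Df(0)=I$ and $Df(2^{-n})=-I$. Hence $(ii)$ and \eqref{osc} fail at $0$, as does any criterion asking convex combinations of nearby derivatives to be surjective.
\medskip

Section \ref{proof} contains the proof of Theorem \ref{main}. In Section \ref{counter} we show that, in infinite dimension, $(i)$ and a uniformly bounded right-inverse of $Df$ do not give a continuous right-inverse on any open set (Theorem \ref{nosection}). In Section \ref{unique} we remove the uniformity from $(iv)$, which yields a local and a global inversion theorem (Theorem \ref{inversion}). We then show that Fr\'echet differentiability cannot be removed from $(iv)$ (Theorem \ref{noninjective}). Problems with loss of derivatives are not treated here.

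\section{Proof of Theorem \ref{main}}\label{proof}

The proof in \cite{ES2} glues directions of descent by a partition of unity. This is possible because, under $(ii)$, a direction which is good at $x$ is good for arbitrarily short steps from all nearby points. Under $(H)$, it is only good for steps whose length is not too small compared with the distance to $x$. We therefore argue differently. We first construct approximate solutions depending on finitely many parameters, by induction on their number. At each stage, Baire's theorem is applied to the closed set where the construction fails, a device familiar from the study of everywhere differentiable maps. We then pass to arbitrary parameters by means of a nerve, and conclude by the iteration of Graves \cite{Gr}.
\medskip

For $x,x'\in U$ and $k\in Y$, define
\[
\Delta(x,x',k)=\max\big\{0,\ \|x'-x\|-m\|k\|,\ \|f(x')-f(x)-k\|-a\|k\|\big\}.
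\]
This function is continuous, and for $s,t\ge0$,
\begin{equation}\label{sub}
\Delta(x,x'',(s+t)k)\le\Delta(x,x',sk)+\Delta(x',x'',tk).
\end{equation}
Inequalities between functions of a parameter $z\in Z$ are meant pointwise. Given continuous maps $u:Z\to U$, $k:Z\to Y$ and $\eta:Z\to(0,\infty)$, a \emph{lift} of $(u,k,\eta)$ over a subset of $Z\times[0,1]$ is a continuous map $H$ from this subset to $U$ such that
\begin{equation}\label{lift}
H(z,0)=u(z),\qquad \Delta\big(u(z),H(z,t),tk(z)\big)<\eta(z).
\end{equation}

\begin{lemma}\label{collar}
Let $Z$ be a metric space and $\Sigma\subset Z$ a closed set. Every lift over $\Sigma\times[0,1]$ extends to a lift over $\{(z,t):t\le\lambda(z)\}$, for some continuous $\lambda:Z\to[0,1]$ equal to $1$ on $\Sigma$.
\end{lemma}

\begin{proof}
By Dugundji's theorem \cite{Du}, a continuous map from a closed subset of a metric space to $X$ has a continuous extension. So $H$ extends to a map $Z\times[0,1]\to X$ with $H(\cdot,0)=u$. The set of those $z$ for which $H(z,t)\in U$ and \eqref{lift} holds for all $t\in[0,1]$ is open and contains $\Sigma$. Take $\lambda$ vanishing outside this set.
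\end{proof}

The next proposition is the heart of the proof.

\begin{proposition}\label{onedir}
Let $w\in Y$ be a unit vector, $Z$ a compact polyhedron, $u:Z\to U$ a continuous map, and $T>0$ with $mT<d(u)$. For every $\eta>0$ there is a continuous $H:Z\times[0,T]\to U$ such that $H(\cdot,0)=u$ and $\Delta(u,H(\cdot,t),tw)\le\eta$ for all $t\in[0,T]$.
\end{proposition}

\begin{proof}
We use induction on $n=\dim Z$, starting from the empty polyhedron. Let $n\ge0$ and assume the statement in dimensions less than $n$. Fix $\kappa>0$.

Call $(x,t)\in U\times(0,\infty)$ \emph{good} if $\bar B(x,(m+1)t)\subset U$ and the following holds. For every $n$-simplex $\sigma$, all continuous maps $u:\sigma\to\bar B(x,(m+1)t)$, $\tau:\sigma\to[0,t]$, and every $\eta>0$, there is a continuous $u':\sigma\to U$ with
\[
u'=u\ \text{ on }\{\tau=0\},\qquad\Delta(u,u',\tau w)\le\kappa t+\eta .
\]
Let $G$ be the set of $x_0\in U$ for which there is $\rho>0$ such that all pairs in $B(x_0,\rho)\times(0,\rho)$ are good. This set is open. Below, $Z$ is a compact polyhedron of dimension at most $n$.
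\medskip

\emph{Step 1. Let $u:Z\to G$ be continuous and $\kappa'>\kappa$. For every small enough $t>0$ there is a continuous $u':Z\to U$ with $\Delta(u,u',tw)\le\kappa't$.}

By compactness, all the pairs $(u(z),t)$ are good when $t$ is small. Fix such a $t$ and let $\eta=\frac t2\min\{1,\kappa'-\kappa\}$. Triangulate $Z$ so that $u$ oscillates by at most $t/2$ on each simplex, and let $\Sigma$ be the $(n-1)$-skeleton. The induction hypothesis gives a lift of $(u,tw,\eta)$ over $\Sigma\times[0,1]$. Extend it by Lemma \ref{collar} and put $u_1(z)=H(z,\lambda(z))$. Then $\Delta(u,u_1,\lambda tw)<\eta$.

Let $\sigma$ be an $n$-simplex and $x$ a point of $u(\sigma)$. On $\sigma$ we have $\|u_1-x\|\le mt+\eta+t/2\le(m+1)t$. Since $(x,t)$ is good, there is $u':\sigma\to U$ with $\Delta(u_1,u',(1-\lambda)tw)\le\kappa t+\eta$, and $u'=u_1$ on $\partial\sigma$. These maps, together with $u_1|_\Sigma$, define a continuous map $u'$ on $Z$. By \eqref{sub}, $\Delta(u,u',tw)\le\kappa t+2\eta\le\kappa't$.
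\medskip

\emph{Step 2. Let $u:Z\to G$ be continuous, with $\dist(u,X\setminus G)>(m+\kappa)T$, and let $\eta>0$. There is a continuous $H:Z\times[0,T]\to U$ with $H(\cdot,0)=u$ and $\Delta(u,H(\cdot,t),tw)\le\kappa t+\eta$.}

We use an ordering argument in the style of Brezis and Browder \cite{BB}. Choose $\kappa'>\kappa$ with $(\kappa'-\kappa)T\le\eta/2$ and $\dist(u,X\setminus G)>(m+\kappa')T$. In $[0,T]\times C(Z,X)$, consider the sets
\begin{align*}
\mathcal A&=\{(t,u'):\ u'(Z)\subset U,\ \Delta(u,u',tw)\le\kappa't\},\\
\mathcal O&=\{(t,u'):\ u'(Z)\subset U,\ \Delta(u,u',tw)<\kappa't+\eta/2\}.
\end{align*}
If $(t,u')\in\mathcal A$, then $\|u'-u\|\le(m+\kappa')T$, so $u'(Z)\subset G$. The same bound shows that $\mathcal A$ is closed. As $Z$ is compact, $\mathcal O$ is an open neighborhood of $\mathcal A$.

Call $(t,u')\in\mathcal A$ \emph{reachable} if it is joined to $(0,u)$ by a continuous path $s\mapsto(s,H_s)\in\mathcal O$, $0\le s\le t$. We must find a reachable point with $t=T$. Suppose that $(t_1,u_1)$ and $(t_2,u_2)$ belong to $\mathcal A$ and to a convex subset of $\mathcal O$, with $t_1<t_2$. If the first is reachable, then so is the second: append a segment to the path.

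Order $\mathcal A$ by letting $(t_1,u_1)\preceq(t_2,u_2)$ when
\[
t_1\le t_2\qquad\text{and}\qquad\Delta(u_1,u_2,(t_2-t_1)w)\le\kappa'(t_2-t_1).
\]
This is a partial order by \eqref{sub}, and it implies $\|u_2-u_1\|\le(m+\kappa')(t_2-t_1)$. Hence a nonempty chain of reachable points converges, as $t$ tends to its supremum, to an upper bound in $\mathcal A$. Either this limit belongs to the chain, or it is reachable by the preceding observation. Zorn's lemma gives a maximal reachable point $(t,u')$. If $t<T$, Step 1 applied to $u'$ gives strictly larger elements of $\mathcal A$ arbitrarily close to $(t,u')$. These are reachable, a contradiction.
\medskip

\emph{Step 3. One has $G=U$.}

Suppose that $K=U\setminus G$ is nonempty. Being closed in $U$, it is a Baire space. Put
\[
C=2m+\kappa+2,\qquad\eps=\frac\kappa{C+m+2}.
\]
Let $K_j$ be the set of $p\in K$ for which there is $v_p\in X$ such that, whenever $\|x'-p\|\le1/j$ and $0\le s\le1/j$, the points $x'$ and $x'+sv_p$ lie in $U$ and
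\[
\Delta(x',x'+sv_p,sw)\le\eps(\|x'-p\|+s).
\]
By $(H)$, $K=\bigcup_jK_j$. So there are $j$, $x_0\in K$ and $r>0$ such that $B(x_0,2r)\subset U$ and the closure of $K_j$ contains $K\cap B(x_0,2r)$.

Let $x\in B(x_0,r)$, and let $t>0$ satisfy $Ct<r$ and $(C+m+1)t\le1/j$. We claim that $(x,t)$ is good. Let $u$, $\tau$, $\eta$ be as in the definition.

If $B(x,Ct)$ meets $K$, it contains a point $p\in K_j$. Then $\|u-p\|\le(C+m+1)t$, and $u'=u+\tau v_p$ satisfies $\Delta(u,u',\tau w)\le\eps(C+m+2)t=\kappa t$.

Otherwise $B(x,Ct)\subset G$, so that $\dist(u,X\setminus G)\ge(m+\kappa+1)t$. We apply Step 2 with $T=t$ and take $u'(z)=H(z,\tau(z))$.

In both cases $u'=u$ where $\tau=0$, and the claim follows. Thus $x_0\in G$, which is absurd.
\medskip

Finally, given $u$, $T$, $\eta$ as in the proposition, choose $\kappa$ with $(m+\kappa)T<d(u)$ and $\kappa T\le\eta/2$. By Step 3, we may apply Step 2 with $\eta/2$ in place of $\eta$. This completes the induction.
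\end{proof}

We now let the direction vary.

\begin{lemma}\label{alldir}
Let $Z$ be a compact polyhedron, and let $u:Z\to U$, $k:Z\to Y$ be continuous, with $m\|k\|<d(u)$. For every $\eta>0$ there is a continuous $u':Z\to U$ such that $\Delta(u,u',k)\le\eta$, and $u'=u$ on $\{k=0\}$.
\end{lemma}

\begin{proof}
Take $0<\eps\le\eta/2$ with $m\|k\|+2\eps<d(u)$. There are unit vectors $w_1,\dots,w_N$ and continuous functions $\tau_i\ge0$ with
\[
\sum\tau_i\le\|k\|,\qquad\Big\|k-\sum\tau_iw_i\Big\|\le\eps .
\]
For instance, take $\tau_i=(\|k\|-\eps/2)^+\chi_i$, where $(\chi_i)$ is a fine partition of unity on the compact set $\{\|k\|\ge\eps/2\}$. Splitting the terms, we may assume that $\tau_i\le T:=\eps/m$.

Put $u_0=u$ and $u_i(z)=H_i(z,\tau_i(z))$, where $H_i$ is given by Proposition \ref{onedir} for $w_i$, $u_{i-1}$, $T$ and the error $\eps/N$. This is legitimate since, by induction, $\|u_{i-1}-u\|\le m\|k\|+\eps$, so that $d(u_{i-1})>mT$. Adding the errors, we find that $u'=u_N$ is suitable.
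\end{proof}

Next we remove the compactness of the parameter space.

\begin{lemma}\label{universal}
Let $\Omega=\{(x,k,\eta)\in U\times Y\times(0,\infty):\ m\|k\|+\eta<d(x)\}$. There is a continuous map $\Phi:\Omega\to U$ such that $\Delta(x,\Phi(x,k,\eta),k)\le\eta$.
\end{lemma}

\begin{proof}
Cover the open set $\Omega$ by balls contained in it, so small that
\begin{equation}\label{small}
\|x-\tilde x\|+\|f(x)-f(\tilde x)\|+(m+2)\|k-\tilde k\|+\tilde\eta/2\le\eta
\end{equation}
for any two points $(x,k,\eta)$, $(\tilde x,\tilde k,\tilde\eta)$ of the same ball. Metric spaces are paracompact and fully normal \cite{St}. So there is a locally finite partition of unity $(\chi_i)$ on $\Omega$ such that, for each $p\in\Omega$, the sets $V_i=\{\chi_i>0\}$ containing $p$ all lie in one of these balls. Let $\mathcal N$ be the nerve of $(V_i)$, with the weak topology. The map $\pi:\Omega\to\mathcal N$ with barycentric coordinates $\chi_i$ is continuous. Define $\psi:\mathcal N\to\Omega$ by sending the vertex $i$ to a point of $V_i$ and extending affinely. Then $p$ and $\psi(\pi(p))$ always lie in a common ball.

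Write $\psi=(u,k,2\eta)$, so that $u$, $k$, $\eta$ are now functions on $\mathcal N$. We construct compatible lifts of $(u,k,\eta)$ over $\sigma\times[0,1]$, for all simplices $\sigma$ of $\mathcal N$, by induction on $\dim\sigma$. Suppose that $H$ is known over $\partial\sigma\times[0,1]$. Extend it to $\{t\le\lambda(z)\}$ by Lemma \ref{collar}, and put $u_1(z)=H(z,\lambda(z))$. On $\sigma$,
\[
d(u_1)\ge d(u)-m\lambda\|k\|-\eta>m(1-\lambda)\|k\| .
\]
Apply Lemma \ref{alldir} on $\sigma\times[0,1]$ to the maps $(z,t)\mapsto u_1(z)$ and $(z,t)\mapsto(t-\lambda(z))^+k(z)$, with an error less than $\min_\sigma\big(\eta-\Delta(u,u_1,\lambda k)\big)$. The resulting map equals $u_1(z)$ when $t=\lambda(z)$. We use it to define $H$ for $t\ge\lambda(z)$, and \eqref{sub} shows that we obtain a lift.

The map $H(\cdot,1)$ is continuous on each simplex, hence on $\mathcal N$. By \eqref{small}, $\Phi(p)=H(\pi(p),1)$ has the required property.
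\end{proof}

We can now prove Theorem \ref{main}. Since $\|\Phi(x,k,\eta)-x\|\le m\|k\|+\eta$, the formula $\Phi(x,0,0)=x$ extends $\Phi$ continuously. For $(x,y)\in\mathcal D$, put
\[
\mu=\min\Big\{M,\ \frac12\Big(\frac m{1-a}+\frac{d(x)}{\|y-f(x)\|}\Big)\Big\},\qquad\eps=\frac{(1-a)\mu-m}{1+\mu},
\]
with $\mu=M$ when $y=f(x)$. These functions are continuous on $\mathcal D$, and
\[
0<\eps<1-a,\qquad m+\eps=\mu(1-a-\eps),\qquad\mu\|y-f(x)\|<d(x).
\]
Define inductively
\[
x_0=x,\qquad k_j=y-f(x_j),\qquad x_{j+1}=\Phi(x_j,k_j,\eps\|k_j\|).
\]
If $\mu\|k_j\|<d(x_j)$, then $x_{j+1}$ is well defined, and
\[
\|x_{j+1}-x_j\|\le(m+\eps)\|k_j\|,\qquad\|k_{j+1}\|\le(a+\eps)\|k_j\| .
\]
Therefore $d(x_{j+1})>\mu(a+\eps)\|k_j\|\ge\mu\|k_{j+1}\|$, and the induction continues. The $x_j$ are continuous functions of $(x,y)$ and converge locally uniformly. Their limit $S$ satisfies $\|S(x,y)-x\|\le\mu\|y-f(x)\|<d(x)$. So it takes its values in $U$, and $f(S(x,y))=y$ because $k_j\to0$. $\square$

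\section{A Lipschitz map without continuous right-inverse}\label{counter}

The map of Example A is not Lipschitz, and by Corollary \ref{cor} no finite-dimensional counterexample can be. In infinite dimension the situation is different.

\begin{theorem}\label{nosection}
There are a separable Banach space $X$ and a Lipschitz, G\^ateaux differentiable map $f:X\to\ell^2$, with $f(0)=0$, such that $Df(x)$ has a linear right-inverse bounded uniformly in $x$, but $f$ has no continuous right-inverse on any nonempty open subset of $\ell^2$.
\end{theorem}

We start from a smooth map which has a topological obstruction and a circle of critical points. We then hide these points in directions which tend weakly to $0$ as the scale shrinks; this is the usual way of separating G\^ateaux from Fr\'echet derivatives. We shall use the fact that a Lipschitz, G\^ateaux differentiable map is Hadamard differentiable, so that the chain rule applies to it (see \cite{ES2}).
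\medskip

\emph{Step 1. The obstruction.} Let $\mathcal H$ be the real space $L^2(\R)$, let $E=\C\oplus\mathcal H$, and let $\mathbb S$ be the unit sphere of $E$. Choose a smooth function $\varrho$ with $\varrho'>0$ on $(0,\infty)$, $\varrho(r)=r^2$ for $r\le1$ and $\varrho(r)=r$ for $r\ge2$. For $z\in\C$ and $(\zeta,h)\in\mathbb S$, put
\[
F_0(z,\zeta,h)=\varrho(|z|)\frac{z^2}{|z|^2}+\zeta\in\C .
\]
This map is smooth, with bounded derivative. For each $b>0$, its derivative has a uniformly bounded right-inverse on $\{\max(|z|,\|h\|)\ge b\}$: vary $z$ if $|z|\ge b$, and vary $(\zeta,h)$ if $\|h\|\ge b$. There is no continuous right-inverse of $F_0$ on the circle $|y|=2$. Indeed, $z^2$ would have the same argument as $y-\zeta$, with $|\zeta|\le1$. Its winding number would be $1$, which is odd.

Near the circle $\Gamma=\{z=0,\ h=0\}$ we use the coordinates $\theta\in\R$ and $x=(\xi,k)\in E$, where $\xi=\xi_1+i\xi_2$ and $r=\|x\|<1/2$, given by
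\[
z=e^{i\theta/2}\xi,\qquad\zeta=(1-\|k\|^2)e^{i\theta},\qquad h=(2-\|k\|^2)^{1/2}k .
\]
The derivative of this parametrization and its inverse are bounded. The points $(\theta,x)$ and $(\theta+2\pi,Jx)$ are identified, where $J(\xi,k)=(-\xi,k)$. In these coordinates,
\begin{equation}\label{model}
F_0=e^{i\theta}\big(1+2\xi_1^2-r^2+2i\xi_1\xi_2\big).
\end{equation}

\emph{Step 2. A family of functions on $\mathbb S$.} For $\tau\in[0,1]$ and $u^2+v^2\le1$, let
\[
p_\tau(u,v)=\Big(u-\frac{1-\tau}{\sqrt2}\Big)\Big(u-\tau v+\sqrt{\tfrac12+\tau^2}\Big)\Big(2(1-\tau)+\frac\tau{u+\sqrt{3/2}}\Big).
\]
Then $p_0(u,v)=2u^2-1$ and $p_1(u,0)=u$. Let $e_s\in\mathcal H$ be the translate by $s$ of a smooth, compactly supported function of norm $1$, so that $e_s\to0$ weakly as $s\to\infty$. Let $\tau:\R\to[0,1]$ be smooth and even, with $\tau(s)=0$ for $|s|\le1$ and $\tau(s)=1$ for $|s|\ge2$. Define
\[
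P_s(x)=p_{\tau(s)}\big(\operatorname{sgn}(s)\,\xi_1,\ \langle k,e_{|s|}\rangle\big)\quad(s\ne0),\qquad P_0(x)=2\xi_1^2-1 .
\]
This is a smooth function of $(s,x)\in\R\times\mathbb S$, and
\begin{equation}\label{limit}
P_{-s}(Jx)=P_s(x),\qquad P_s(x)\to\pm\xi_1\ \text{ as }s\to\pm\infty .
\end{equation}
If $\nabla$ is the gradient on $\mathbb S$, there are constants $c,C>0$ such that
\begin{equation}\label{cC}
P_s^2+\|\nabla P_s\|^2\ge c^2,\qquad|P_s|+\|\nabla P_s\|+|\partial_sP_s|\le C .
\end{equation}
Only the lower bound needs a proof. The third factor of $p_\tau$ is positive. The first factor vanishes only where $u\ge0$, and the second is positive there. Each of these two factors vanishes on a hyperplane at distance less than $1$ from the origin, hence transverse to $\mathbb S$. So $P_s$ and $\nabla P_s$ have no common zero. Finally, $P_s^2+\|\nabla P_s\|^2$ is a continuous function of $(\tau,u,v)$, which ranges over a compact set.
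\medskip

\emph{Step 3. Removal of the critical points.} Let $r_0<1/2$ be small, depending only on $c$ and $C$. Choose a smooth nondecreasing function $\nu(r)\ge r$, equal to a constant $\nu_0>0$ near $0$ and to $r$ for $r\ge r_0$. Choose smooth functions $\alpha,\beta\ge0$ on $(0,\infty)$, vanishing for $r\ge r_0$, such that
\[
r(|\alpha'|+|\beta'|)\le\frac c{2C},\qquad\beta\to\infty\ \text{ and }\ \alpha/\beta\to\infty\quad\text{as }r\to0 .
\]
Small multiples of $\log(1/r)$ and of its square root, suitably cut off, will do. Put
\[
s(\theta,r)=\alpha(r)\cos\tfrac\theta2+\beta(r)\sin\tfrac\theta2,\qquad\varphi(\theta,x)=r\,\nu(r)\,P_{s(\theta,r)}(x/r),\qquad\varphi(\theta,0)=0 .
\]
Then $\varphi(\theta+2\pi,Jx)=\varphi(\theta,x)$, and $\varphi=2\xi_1^2-r^2$ for $r\ge r_0$. In view of \eqref{model}, we can define $F:\C\times\mathbb S\to\C$ by
\[
F=e^{i\theta}(1+\varphi+2i\xi_1\xi_2)\ \text{ on }\{r\le r_0\},\qquad F=F_0\ \text{ elsewhere}.
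\]
This map is continuous, and smooth off $\Gamma$. On $\{r\le r_0\}$ we have $|\varphi|\le Cr_0^2\le1/2$, hence $|F|<2$. So $F$ still has no continuous right-inverse on the circle $|y|=2$.

Let $0<r\le r_0$. The gradient $\nabla_x\varphi$ has the radial component $(\nu+r\nu')P_s+r\nu\,\partial_rs\,\partial_sP_s$ and the tangential component $\nu\nabla P_s$. Moreover, $|\partial_\theta s|\le\frac c{2C}\log(r_0/r)$. By \eqref{cC}, $\nabla_x\varphi$ is bounded and
\[
\|\nabla_x\varphi\|\ge c\nu/2,\qquad|\partial_\theta\varphi|\le c\nu .
\]
In particular $F$ is Lipschitz. Restrict $e^{-i\theta}DF$ to the plane spanned by the unit vector $v=\nabla_x\varphi/\|\nabla_x\varphi\|$ and by $\partial_\theta$. The determinant of this restriction is
\[
\|\nabla_x\varphi\|(1+\varphi)-\partial_v(2\xi_1\xi_2)\,(\partial_\theta\varphi-2\xi_1\xi_2)\ \ge\ \frac{c\nu}4-2r(c\nu+r^2)\ \ge\ \frac{c\nu_0}8,
\]
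if $r_0$ is small enough. Thus $DF$ has a uniformly bounded right-inverse on $\{0<r\le r_0\}$. The same is true outside $\{r\le r_0\}$ by Step 1, since $\max(|z|,\|h\|)\ge r_0/2$ there.

Now fix $\theta$. As $r\to0$, $s(\theta,r)$ tends to $+\infty$ or to $-\infty$. The sign is that of $\cos\frac\theta2$, or that of $\sin\frac\theta2$ if the cosine vanishes. For $\omega\in\R$ and $x\ne0$, we have
\[
s(\theta+t\omega,t\|x\|)-s(\theta,t\|x\|)=O(t\log(1/t))\quad\text{as }t\to0^+ .
\]
So \eqref{limit} gives $t^{-1}\varphi(\theta+t\omega,tx)\to\pm\nu_0\xi_1$, with a sign depending only on $\theta$. This also holds for $x=0$. Hence $F$ has at $(\theta,0)$ the G\^ateaux derivative
\[
(\omega,x)\mapsto e^{i\theta}(\pm\nu_0\xi_1+i\omega),
\]
which again has a uniformly bounded right-inverse.
\medskip

\emph{Step 4. From the sphere to a Banach space.} The use of $\ell^1$ in this step is suggested by the Lipschitz quotients of \cite{JLPS}. Let $\mathfrak g$ be the space of skew-symmetric Hilbert--Schmidt operators on the real Hilbert space $E$, and fix $p=(0,h_0)\in\mathbb S$. Define
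\[
q:\ell^1(\mathfrak g)\to\mathbb S,\qquad q(A)=\lim_{n\to\infty}e^{A_n}\cdots e^{A_1}p .
\]
The factors are orthogonal operators, and $\|e^{A}-e^{A'}\|\le\|A-A'\|$ for $A,A'\in\mathfrak g$. So $q$ is well defined and $1$-Lipschitz. It is smooth in any finite set of variables, hence G\^ateaux differentiable, by density of the finitely supported directions.

As $j\to\infty$, the partial derivative of $q$ with respect to $A_j$ converges in norm to the map $A'\mapsto A'q(A)$ from $\mathfrak g$ to the tangent space $q(A)^\perp$. This map has the right-inverse $y\mapsto y\otimes q(A)-q(A)\otimes y$, of norm $\sqrt2$. Therefore $Dq(A):\ell^1(\mathfrak g)\to q(A)^\perp$ has a right-inverse of norm at most $2$.

On $X_1=\C\times\ell^1(\mathfrak g)$, the map $F_1(z,A)=F(z,q(A))$ is thus Lipschitz and G\^ateaux differentiable, and its derivative has a uniformly bounded right-inverse. It vanishes at $0$, and has no continuous right-inverse on the circle $|y|=2$. Finally, let
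\[
f:\ell^2(X_1)\to\ell^2(\C),\qquad f\big((x_j)_{j\ge1}\big)=\big(j^{-1}F_1(jx_j)\big)_{j\ge1}.
\]
This map is Lipschitz, and G\^ateaux differentiable by dominated convergence. Its derivative is diagonal and has a uniformly bounded right-inverse. A nonempty open subset of $\ell^2(\C)$ contains a finitely supported sequence. For $j$ large, it also contains the circle obtained by letting the $j$-th term of this sequence run through $|y_j|=2/j$. A continuous right-inverse of $f$ on this circle would give one of $F_1$ on $|y|=2$. Theorem \ref{nosection} is proved. $\square$
\medskip

Here the derivative has a kernel, while in Example A it is invertible but unbounded. We do not know whether there is a Lipschitz counterexample with invertible derivative.

\section{An inverse function theorem without continuity of the derivative}\label{unique}

The continuity of $S$ in its first variable leads to uniqueness.

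\begin{theorem}\label{inversion}
Let $f:U\to Y$ be Fr\'echet differentiable. Assume that every $Df(x)$ is invertible and that $\|Df(x)^{-1}\|$ is locally bounded. Then $f$ is a local homeomorphism, and its local inverses are Fr\'echet differentiable. If $\|Df(x)^{-1}\|\le m$ on $U$, then:

\noindent $(a)$ when $U=B$ and $f(0)=0$, there is exactly one continuous right-inverse $g$ on $B(0,R/m)$ with $g(0)=0$, and it is $m$-Lipschitz;

\noindent $(b)$ when $U=X$, $f$ is a homeomorphism onto $Y$, with $m$-Lipschitz inverse.
\end{theorem}

Under $(ii)$ and $(iii)$, a Neumann series gives a right-inverse of $Df(x)$ of norm at most $m/(1-a)$. So $(a)$ shows that the word ``uniformly'' can be deleted from $(iv)$.

\begin{proof}
For the local statement we may also assume that $\|Df^{-1}\|\le m$ on $U$. Then $(H)$ holds with $a=0$. Let $S$ be given by Theorem \ref{main}. Its existence shows that $f$ is open. Also, each fiber of $f$ is discrete, since the Fr\'echet derivative at each of its points is bounded from below.

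Any $x_0\in U$ is the center of a ball $V$ such that $V\times f(V)\subset\mathcal D$. For $y\in f(V)$, the map $S(\cdot,y)$ sends the connected set $V$ into a discrete fiber, so it is constant. Since $S(x,y)=x$ whenever $f(x)=y$, the map $f$ is injective on $V$. Its local inverse $g$ agrees with $S(x_0,\cdot)$ near $f(x_0)$, so $\|g(y)-x_0\|\le M\|y-f(x_0)\|$ there. Inserting $g(y)$ in the first-order expansion of $f$ at $x_0$, we get $Dg(f(x_0))=Df(x_0)^{-1}$ in the sense of Fr\'echet.

In case $(a)$, existence follows from Theorem \ref{main}. Two continuous right-inverses agree on a closed set, which is also open by local injectivity. This gives uniqueness. In case $(b)$, we have $\mathcal D=X\times Y$ and may take $V=X$, so $f$ is bijective. In both cases, the Lipschitz bound follows from the mean value inequality.
\end{proof}

\begin{remark}
In contrast with \v Cernavski\u\i's theorem, the local bound is needed in infinite dimension. Bessaga \cite{Be} constructed a smooth diffeomorphism from $\ell^2$ onto $\ell^2\setminus\{0\}$ which is the identity outside a ball. Insert rescaled copies of it in the balls $B(2^{-n}e,4^{-n})$, with $\|e\|=1$, as in Example B. The resulting map has an invertible Fr\'echet derivative everywhere and fixes $0$, but it omits the points $2^{-n}e$.
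\end{remark}

Our last result shows that $(i)$--$(iii)$ and the invertibility of $Df$ do not imply uniqueness. It also shows that \eqref{osc} cannot be dropped from the global inversion theorem of \cite{HZ}. Earlier examples of non-injectivity, such as the one in \cite{HZ}, prescribe an invertible derivative at one point only.

\begin{theorem}\label{noninjective}
There is a Lipschitz, G\^ateaux differentiable map $f:\ell^2\to\ell^2$, with $f(0)=0$, which has the following properties. The derivative $Df$ is continuous for the strong operator topology, each $Df(x)$ is invertible with $\|Df(x)^{-1}\|\le4/3$, and $x\mapsto(x_0,f(x))$ is a homeomorphism from $\ell^2$ onto $\R\times\ell^2$, where $x_0$ is the first coordinate of $x$. In particular, $f$ is not injective on any nonempty open set, and it has infinitely many continuous right-inverses vanishing at $0$.
\end{theorem}

\begin{proof}
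We use the spirals of Nash \cite{Na}. Let $\eps_n=2^{-n-3}$, $E_0=\R$ and $\xi_0=1$. Suppose that we have Euclidean spaces $E_0,\dots,E_n$ and a smooth map $\xi_n$, with bounded derivative, from $E_0\times\dots\times E_{n-1}$ to the unit sphere of $E_n$. Choose unit vectors $l_1,\dots,l_N\in E_n$ and smooth real functions $b_j$ on this sphere such that $\sum b_j^2=1$ and $|\xi-l_j|\le\eps_n/4$ on the support of $b_j$. Let $E_{n+1}=\C^N$, viewed as a real space, and
\[
\xi_{n+1}(x_0,\dots,x_n)=\big(b_j(\xi_n)\,e^{i\lambda\langle l_j,x_n\rangle}\big)_{1\le j\le N},\qquad\gamma_{n+1}=\frac2{i\lambda}\,\xi_{n+1}.
\]
Then $\xi_{n+1}$ is a smooth field of unit vectors with bounded derivative, and
\[
D\gamma_{n+1}\,v=2\big(b_j(\xi_n)\,e^{i\lambda\langle l_j,x_n\rangle}\langle l_j,v_n\rangle\big)_j+O(\|v\|/\lambda).
\]
We fix $\lambda$ so large that
\begin{equation}\label{spiral}
|\gamma_{n+1}|\le\eps_n,\qquad\big|D\gamma_{n+1}\,v-2\langle\xi_n,v_n\rangle\xi_{n+1}\big|\le\eps_n\|v\| .
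\end{equation}
Let $X=\bigoplus_{n\ge0}E_n$ and $Y=\bigoplus_{n\ge1}E_n$ be the Hilbert sums, and define
\[
f(x)=\big(x_{n+1}-\gamma_{n+1}(x_0,\dots,x_n)\big)_{n\ge0},\qquad A(x)v=\big(v_{n+1}-D\gamma_{n+1}(x)v\big)_{n\ge0}.
\]
The terms of $A(x)v$ are continuous in $x$, and are bounded by the square-summable sequence $|v_{n+1}|+2|v_n|+\eps_n\|v\|$. So $A$ is bounded and strongly continuous, and $f(x+v)-f(x)=\int_0^1A(x+tv)v\,dt$. Hence $f$ is Lipschitz, with G\^ateaux derivative $A$.

By \eqref{spiral}, $A(x)$ lies within distance $1/4$ of the operator
\[
T(x)v=\big(v_{n+1}-2\langle\xi_n,v_n\rangle\xi_{n+1}\big)_{n\ge0}.
\]
Write $v_n=t_n\xi_n+v_n^\perp$ with $v_n^\perp\perp\xi_n$, and note that $v_0^\perp=0$. Then $T(x)$ is the orthogonal sum of the identity on $(v_n^\perp)_{n\ge1}$ and of the map $(t_n)_{n\ge0}\mapsto(t_{n+1}-2t_n)_{n\ge0}$. The latter differs from $-2I$ by an operator of norm $1$. So $T(x)$ is invertible with $\|T(x)^{-1}\|\le1$, and therefore $A(x)$ is invertible with $\|A(x)^{-1}\|\le4/3$.

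Given $x_0\in\R$ and $y\in Y$, the equation $f(x)=y$ is solved uniquely by the recursion $x_{n+1}=y_{n+1}+\gamma_{n+1}(x_0,\dots,x_n)$. Since $|\gamma_{n+1}|\le\eps_n$, the solution belongs to $X$ and depends continuously on $(x_0,y)$. It remains to replace $f$ by $f-f(0)$.
\end{proof}

\end{document}
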